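# Every n-point metric embeds in ℝ³ with distortion n^{1/2+o(1)}: the optimal exponent in all odd dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1990 Matoušek showed that the worst-case distortion needed to embed an $n$-point metric space into $\mathbb R^d$, for fixed $d$, lies between $\Omega(n^{1/\lceil d/2\rceil})$ and $O(n^{2/d}\log^{3/2}n)$. This leaves a polynomial gap in every odd dimension $d\ge3$. We close it by showing that the exponent of the lower bound is the correct one.

## 1. Introduction

An injective map $f$ between metric spaces has distortion $\mathrm{Lip}(f)\,\mathrm{Lip}(f^{-1})$. Let $c_d(n)$ be the least number such that every $n$-point metric space embeds into Euclidean $\mathbb R^d$ with distortion at most $c_d(n)$.

**Previous results.** Matoušek [13] proved that $c_1(n)=\Theta(n)$ and that, for fixed $d\geq 2$,
$$\Omega\big(n^{1/\lceil d/2\rceil}\big)\le c_d(n)\le O\big(n^{2/d}\log^{3/2}n\big);\tag{1}$$
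see also [14, §1]. The exponents agree for even $d$. For $d=3$ they are $1/2$ and $2/3$, and for $d=5$ they are $1/3$ and $2/5$.

Better upper bounds are known for special classes, such as $O(n^{1/(d-1)})$ for weighted trees [9]. To my knowledge, neither exponent in (1) has been improved for general metrics in any odd dimension $d\ge3$.

**The new result.**

**Theorem 1.** For every integer $m\ge2$ there is a constant $C_m$ such that every metric space with $n\geq2$ points embeds into $\mathbb R^{2m-1}$ with distortion at most
$$n^{1/m}\exp\big(C_m(\log n)^{2/3}\big).$$

No assumption is made on the aspect ratio. Combining Theorem 1 with Matoušek's bounds determines the exponent in every dimension.

**Corollary 2.** For every fixed $d\geq1$, we have $c_d(n)=n^{1/\lceil d/2\rceil+o(1)}$. In particular, $c_3(n)=n^{1/2+o(1)}$.

Whether the subpolynomial factor can be removed remains open. The only nonelementary result used to prove Theorem 1 is Bourgain's theorem [4]: every $n$-point metric embeds into Hilbert space with distortion $O(\log n)$.

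**Method.** The starting point is the embedding of Banihashem, Hajiaghayi, Kowalski, Olkowski and Springer [2], designed for dynamic graphs. It avoids coordinates that measure distances to sets. At each scale it takes a random low-diameter decomposition [3] and gives every cluster an independent random label, which is redrawn when the cluster splits. This uses one coordinate per scale and preserves distances in expectation.

We use random labels in $\mathbb R^{2m-1}$, average over the decomposition, and let all scales share the same coordinates. There are three steps.

1. We build decompositions in which each point has only $m$ possible clusters (§3–4). The averaged labels then lie on simplices of dimension $m-1$, and two generic such simplices in $\mathbb R^{2m-1}$ are disjoint.
2. We group the points into cells. When the scale drops by a large factor $K$, each cell meets far fewer than $K^m$ new cells (§5).
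3. We give the new cells fresh random labels (§6). The simplices have codimension $m$, so only a few pass through any small cube. The construction can therefore be repeated at the next scale.

**Other ideas used.** Step 1 is inspired by the principle that small volume forces small Urysohn width [10, 15]. It uses iterative reweighting, as in [5], and a telescoping of ball volumes, as in [7]. Averaging over random partitions is familiar from [12]. In Step 3, the combination of random placement with local general position follows Gromov and Guth's generalization [8] of the Kolmogorov–Barzdin theorem [11]. Gaining room between scales by raising the metric to a power less than one goes back to Assouad [1].

## 2. Conventions and a reduction

Fix $m\ge2$ and put $d=2m-1$. Constants in $O(\cdot)$ depend only on $m$, and $\log$ is to base 2. Set
$$k=\max\{6,\lceil(\log n)^{1/3}\rceil\},\qquad \varepsilon=1/k,\qquad\theta=1-\varepsilon .$$
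Then $\log n\le k^3$ and $n^\varepsilon\le2^{k^2}$.

Throughout, $\|\cdot\|$ is the **maximum norm**. A *dyadic number* is an integer power of 2. Dyadic cubes and grid cubes are half-open.

We will prove the following statement.

**Theorem 3.** If $X\subset\mathbb R^k$ has $n$ points, then $(X,\|x-y\|^\theta)$ embeds into $(\mathbb R^d,\|\cdot\|)$ with distortion at most $n^{1/m}2^{O(k^2)}$.

*Proof of Theorem 1 from Theorem 3.* Let $(Y,\rho)$ have $n$ points. Let $\rho_1$ be the shortest-path metric of the complete graph on $Y$ with edge lengths $\rho^{1/\theta}$. For at most $n$ nonnegative numbers $a_j$, convexity gives $\sum a_j^{1/\theta}\ge n^{1-1/\theta}(\sum a_j)^{1/\theta}$. Hence
$$n^{-\varepsilon}\rho\le\rho_1^\theta\le\rho .$$

Embed $(Y,\rho_1)$ into a Euclidean space by Bourgain's theorem. Then apply a matrix $G$ with $k$ rows and independent standard Gaussian entries. For a Euclidean unit vector $u$, each of the events
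$$\|Gu\|\le n^{-2/k},\qquad \|Gu\|>\sqrt{2\ln(2kn^2)}$$
has probability at most $n^{-2}$. A union bound over pairs shows that $(Y,\rho_1)$ embeds into $(\mathbb R^k,\|\cdot\|)$ with distortion $2^{O(k^2)}$.

Let $X$ be the image. Then $(Y,\rho)$ embeds into $(X,\|x-y\|^\theta)$ with distortion $2^{O(k^2)}$, and Theorem 3 applies. Passing to the Euclidean norm on $\mathbb R^d$ costs a factor $\sqrt d$. ∎

From now on fix $X\subset\mathbb R^k$ with $|X|=n$, and write $B(x,r)=\{y\in X:\|x-y\|\le r\}$.

For a weight function $w:X\to[1,\infty)$, define a smoothed ball mass by
$$\kappa_{z,r}(y)=\max\{1,\|y-z\|/r\}^{-(k+1)},\qquad \mu_w(z,r)=\sum_{y\in X}w(y)\kappa_{z,r}(y).$$
For $z\in X$ we have $1\le\mu_w(z,r)\le w(X)$.

**Lemma 4.** The function $\mu_w$ has the following properties.

- **(M1)** If $\|z-z'\|+r\le r'$, then $\mu_w(z,r)\le\mu_w(z',r')$.
- **(M2)** If $\lambda\ge1$, then $\mu_w(z,\lambda r)\le\lambda^{k+1}\mu_w(z,r)$.
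- **(M3)** Let $r'\le r$ be dyadic. Suppose $Z\cup\{z\}$ lies in one dyadic cube of side $r$, and the points of $Z$ lie in distinct dyadic cubes of side $r'$. Then $\sum_{z'\in Z}\mu_w(z',r')\le2^{O(k)}\mu_w(z,r)$.

*Proof.* It suffices to compare the kernels at each point $y$. For (M1), if $\|y-z\|\le\lambda r$ with $\lambda\ge1$, then $\|y-z'\|\le\lambda r+r'-r\le\lambda r'$. Property (M2) is immediate.

For (M3), put $u=\|y-z\|$. If $u\le2r$, then $\kappa_{z,r}(y)\ge2^{-k-1}$. For $j\geq0$, at most $(3\cdot2^j)^k$ points of $Z$ are within $2^jr'$ of $y$. So
$$\sum_{z'\in Z}\kappa_{z',r'}(y)\le\sum_{j\ge0}(3\cdot2^j)^k\,2^{-(j-1)(k+1)}=2^{O(k)}.$$
If $u>2r$, then $\|y-z'\|\ge u/2$ for all $z'\in Z$. The sum is then at most $(r/r')^k(2r'/u)^{k+1}\le2^{k+1}\kappa_{z,r}(y)$. ∎

## 3. Cuts whose boundaries overlap at most m − 1 times

We cut out balls at all locations and scales. Each cut has a boundary shell of positive thickness. Reweighting ensures that no point lies in $m$ shells, counted over all scales together.

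**Proposition 5.** There exist a weight $w:X\to[1,\infty)$ with $w(X)\le2n$, a number $1\le\Gamma\le2^{O(k)}$, and a sequence of 1-Lipschitz functions $\varphi_e:X\to[0,a_e]$ with $a_e\to0$, such that:

**(a)** For each $x\in X$, at most $m-1$ indices $e$ satisfy $0<\varphi_e(x)<a_e$.

**(b)** The function $\sigma(x,y)=\sup_e|\varphi_e(x)-\varphi_e(y)|$ satisfies
$$\sigma(x,y)\ge\frac{r}{\Gamma\,\mu_w(x,r)^{1/m}}\qquad\text{whenever }0<r\le\|x-y\|.$$

*Proof.* Put
$$\eta=\big(8\cdot15^{2k+1}\log(4n)\big)^{-1},\qquad\beta=2\cdot7^{k+1}/\eta=2^{O(k)}.$$
For each dyadic $r\le\operatorname{diam}X$, choose a maximal set $Z_r\subseteq X$ with pairwise distances greater than $r$. By volume comparison, each point lies in at most $15^k$ of the balls $B(z,7r)$ with $z\in Z_r$.

Start with $w\equiv1$. Process the pairs $e=(z,r)$, $z\in Z_r$, in order of nonincreasing $r$. The operation for $e$ uses the current weight $w$ and is as follows.

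1. Set $N=\lceil\beta\mu_w(z,r)^{1/m}\rceil$ and $a_e=r/N$.
2. Among the $6N$ disjoint shells
$$S_h=\{x\in X:\ r+ha_e<\|x-z\|<r+(h+1)a_e\},\qquad 0\le h<6N,$$
choose one of least weight, say $S=S_h$.
3. Define $\varphi_e(x)=\min\{a_e,\max\{0,\|x-z\|-r-ha_e\}\}$.
4. Multiply the weight of each point of $S$ by $1+\eta N$.

Note that $0<\varphi_e(x)<a_e$ exactly when $x\in S$. Once $7r$ is below the minimum distance in $X$, all shells are empty. So the weights reach a final value $w^*$ after finitely many operations.

**Claim.** Let $w^-$ and $w^+$ be the weights before and after a finite run of consecutive operations, and suppose $w^+(X)\le4n$. Let $\kappa$ be either the constant 1 or a kernel $\kappa_{z_0,r_0}$ with $r_0$ at least every scale in the run. Then
$$\sum_x\kappa(x)w^+(x)\le2\sum_x\kappa(x)w^-(x).$$

*Proof of the claim.* Call $x$ *$r$-light* if $w^+(B(x,16r))\ge2w^+(B(x,r))$. Every ball around $x$ has weight in $[1,4n]$. Splitting the values of $\log r$ into residue classes modulo 4, we see that $x$ is $r$-light for at most $4\log(4n)$ dyadic values of $r$.

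Consider an operation $(z,r)$ in the run. Suppose $x,x'\in B(z,7r)$ and $\|x-x'\|>2r$. Then $B(x,r)$ and $B(x',r)$ are disjoint, and both lie in $B(x,16r)\cap B(x',16r)$. The center of the one with smaller $w^+$-weight is therefore $r$-light.

Thus the points of $B(z,7r)$ that are not $r$-light form a set of diameter at most $2r$. They meet at most $2N+1\le3N$ shells, so at least $3N$ shells contain only $r$-light points. Let $L$ be the set of $r$-light points in $B(z,7r)$. The current weight satisfies $w\le w^+$, so the chosen shell has $Nw(S)\le w^+(L)$.

The values of $\kappa$ on $B(z,7r)$ differ by a factor of at most $15^{k+1}$. Hence this operation increases $\sum\kappa w$ by
$$\eta N\sum_{x\in S}\kappa(x)w(x)\le15^{k+1}\eta\sum_{x\in L}\kappa(x)w^+(x).$$
Each point belongs to $L$ in at most $15^k\cdot4\log(4n)$ operations. Summing over the run gives $\sum\kappa(w^+-w^-)\le\frac12\sum\kappa w^+$, which proves the claim.

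*Total weight.* One operation adds $\eta Nw(S)\le w(X)$ to the total weight. If the total is at most $2n$ before an operation, it is therefore at most $4n$ afterwards. The claim with $\kappa\equiv1$, applied to all operations so far, then improves this to $2n$. By induction, $w^*(X)\le2n$.

*Property (a).* Suppose $x$ lies in the shell chosen for $(z,r)$, and let $w$ be the weight just before that operation. Apply the claim to the run from this operation until the weights stabilize. It gives
$$2\mu_w(z,r)\ge\mu_{w^*}(z,r)\ge7^{-(k+1)}w^*(x).$$
By the choice of $\beta$, it follows that $1+\eta N>w^*(x)^{1/m}$. But $w^*(x)$ is the product of the factors $1+\eta N$ over all chosen shells containing $x$. So there are fewer than $m$ such shells.

*Property (b).* Choose a dyadic $r'$ with $8r'\le r<16r'$, and choose $z\in Z_{r'}$ with $\|x-z\|\le r'$. Then $\|y-z\|\ge7r'$. For $e=(z,r')$ we thus have $\varphi_e(x)=0$ and $\varphi_e(y)=r'/N$. By (M1),
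$$N\le2\beta\mu_{w^*}(z,r')^{1/m}\le2\beta\mu_{w^*}(x,r)^{1/m}.$$
So (b) holds with the weight $w^*$ and $\Gamma=32\beta$. ∎

Fix these objects and write $\mu=\mu_{w^*}$. The function $\sigma$ is a metric on $X$, and $\sigma(x,y)\le\|x-y\|$.

## 4. A random decomposition with m possible clusters per point

In the next lemma, $\psi_v(x)$ is the probability that $x$ belongs to the cluster named $v$ in a random low-diameter decomposition of $(X,\sigma)$.

**Lemma 6.** For every $s>0$ there are finitely many functions $\psi_v:X\to[0,1]$ with $\sum_v\psi_v\equiv1$ such that:

1. each set $V(x)=\{v:\psi_v(x)>0\}$ has at most $m$ elements;
2. if $V(x)\cap V(y)\ne\emptyset$, then $\sigma(x,y)\le s$;
3. $\sum_v|\psi_v(x)-\psi_v(y)|\le12m\,\sigma(x,y)/s$ for all $x,y$.

*Proof.* Let $J=\{e:a_e>s\}$, a finite set. For $e\in J$, put
$$b_e(x)=\frac{\lceil2a_e/s\rceil}{a_e}\,\varphi_e(x).$$
The multiplier lies in $[2/s,3/s]$. By Proposition 5(a), at most $m-1$ of the numbers $b_e(x)$ are nonintegers.

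Choose a single uniform $\omega\in[0,1)$ and assign $x$ to the cluster named
$$v_\omega(x)=(\lfloor b_e(x)+\omega\rfloor)_{e\in J}.$$
Let $\psi_v(x)=\Pr[v_\omega(x)=v]$, and discard functions that vanish identically.

As $\omega$ increases, only the noninteger coordinates change, and each changes once. This gives (1).

If $v\in V(x)\cap V(y)$, then $|b_e(x)-b_e(y)|<2$ for every $e\in J$. So $|\varphi_e(x)-\varphi_e(y)|\le s$ for these $e$. The same bound is trivial for $e\notin J$. This gives (2).

Statement (3) is trivial if $\sigma(x,y)\ge s/3$. Otherwise $|b_e(x)-b_e(y)|\le3\sigma(x,y)/s<1$ for all $e\in J$. The two numbers can then differ only if one of them is a noninteger, which happens for fewer than $2m$ indices. Each such index separates $x$ from $y$ with probability $|b_e(x)-b_e(y)|$. Thus
$$\Pr[v_\omega(x)\ne v_\omega(y)]\le6m\,\sigma(x,y)/s,$$
and (3) follows. ∎

## 5. Cells with slow branching

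The clusters of Lemma 6 may be too numerous to label independently. We will attach labels to the cells of the following partitions instead.

**Proposition 7.** There are a number $1\le D\le n^{1/m}2^{O(k^2)}$ and, for each dyadic $s$, a partition of $X$ into *$s$-cells*, with the properties below. Two $s$-cells are called *adjacent* if they contain points at $\sigma$-distance at most $s$. In particular, each cell is adjacent to itself.

- **(C1)** If $x,y$ lie in one $s$-cell, or if $\sigma(x,y)\le s$, then $\|x-y\|\le Ds$.
- **(C2)** Each $s$-cell is adjacent to at most $\Delta:=3\cdot7^k$ $s$-cells.
- **(C3)** For every dyadic $K\ge1$, each $s$-cell intersects at most $2^{O(k)}K^{m(1-2\varepsilon)}$ of the $(s/K)$-cells.

The partitions need not be nested.

*Proof.* Put $p=m(1-3\varepsilon)\in[1,m]$. Let $D$ be the least dyadic number that is at least $2k\Gamma(2n)^{1/p}$. Since $1/p\le(1+6\varepsilon)/m$, we have $D\le n^{1/m}2^{O(k^2)}$.

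Define
$$M(x,r)=\min\{\sigma(x,y):y\in X,\ \|x-y\|>r\},$$
with $\min\emptyset=\infty$. This is positive and nondecreasing in $r$. Call a dyadic number $r$ *$s$-good for $x$* if
$$M(x,r)\left(\frac{\mu(x,r)}{2n}\right)^{1/p}\left(\frac r{Ds}\right)^{\varepsilon}\ge2ks.\tag{2}$$

The value $r=Ds$ is good, by Proposition 5(b), the bounds $\mu\ge1$ and $p\le m$, and the choice of $D$. The left side of (2) tends to 0 as $r\to0$. So there is a least good value $r_s(x)\le Ds$. At this value the second and third factors in (2) are at most 1. Therefore
$$M(x,r_s(x))\ge2ks.\tag{3}$$

Assign to $x$ the dyadic cube of side $r_s(x)$ that contains it. Two points belong to the same $s$-cell if they are assigned the same cube.

*(C1).* Points of one cell are within $Ds$ of each other. If $\sigma(x,y)\le s$, then (3) gives $\|x-y\|\le r_s(x)\le Ds$.

*(C2).* Let $\sigma(x,y)\le s$ and $r=r_s(x)$, so that $\|x-y\|\le r$. Any point farther than $2r$ from $y$ is farther than $r$ from $x$. By (3) and (M1),
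$$M(y,2r)\ge M(x,r)-s\ge\Big(1-\frac1{2k}\Big)M(x,r),\qquad\mu(y,2r)\ge\mu(x,r).$$
Bernoulli's inequality gives $2^{1/k}(1-\frac1{2k})\ge1$. Hence $2r$ is $s$-good for $y$, and $r_s(y)\le2r_s(x)$.

By symmetry, $r_s(y)\in\{r/2,r,2r\}$. The cube of $y$ also meets the $r$-neighborhood of the cube of $x$. There are at most $7^k$ such cubes of each of the three sizes.

*(C3).* Fix an $s$-cell whose cube has side $r$, and a point $x_0$ in this cell. Let $x$ be any point of the cell, and put $r'=r_{s/K}(x)$. Every $s$-good value is $(s/K)$-good, so $r'\le r$. The case $r'=r$ accounts for at most one $(s/K)$-cell.

Otherwise $r'=2^{-j}(r/2)$ for some $j\ge0$. The value $r'$ is $(s/K)$-good for $x$, while $r/2$ is not $s$-good for $x$. In particular $M(x,r')\le M(x,r/2)<\infty$. Dividing the two inequalities that come from (2) gives
$$\mu(x,r')\ge K^{-p(1+\varepsilon)}\,2^{jp\varepsilon}\,\mu(x,r/2).$$
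By (M2) and (M1),
$$\mu(x,r/2)\ge4^{-k-1}\mu(x,2r)\ge4^{-k-1}\mu(x_0,r).$$

For fixed $j$, choose one such point $x$ from each $(s/K)$-cell that occurs. These points lie in distinct dyadic cubes of side $r'$. By (M3) and the last two displays, there are at most $2^{O(k)}K^{p(1+\varepsilon)}2^{-jp\varepsilon}$ of them.

Finally, $\sum_{j\geq0}2^{-jp\varepsilon}\le\sum_{j\ge0}2^{-j/k}\le2k$ and $p(1+\varepsilon)\le m(1-2\varepsilon)$. This proves (C3). ∎

## 6. Random labels

### 6.1 Points in general position

We use the moment curve modulo a prime, a standard device in graph drawing [6].

**Lemma 8.** For every integer $A\ge1$ there are $\gamma\in(0,1]$ with $1/\gamma=O(A^d)$ and points
$$P(q,j)\in q+[0,1)^d\qquad(q\in\mathbb Z^d,\ 1\le j\le A)$$
with the following property. Let $F,F'$ be disjoint nonempty sets of at most $m$ pairs $(q,j)$ each. Suppose any two vectors $q$ occurring in $F\cup F'$ are within distance 9. Then the convex hulls of $P(F)$ and $P(F')$ are at distance at least $2\gamma$.

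*Proof.* Choose a prime $\ell\in[10^dA,\,2\cdot10^dA]$. Assign distinct residues $c$ modulo $\ell$ to the pairs $(q\bmod10,\ j)$. Put
$$P(q,j)=q+\ell^{-1}\big(c\bmod\ell,\ c^2\bmod\ell,\ \dots,\ c^d\bmod\ell\big).$$

The set $F\cup F'$ has $h+1$ elements, where $1\le h\le2m-1=d$. Their residues $c_0,\dots,c_h$ are distinct. Let $y_0,\dots,y_h\in\mathbb Z^d$ be the corresponding points multiplied by $\ell$.

Let $Y$ be the $h\times h$ matrix whose $i$th column consists of the first $h$ coordinates of $y_i-y_0$. Modulo $\ell$, its determinant is the Vandermonde determinant of $c_0,\dots,c_h$. So $|\det Y|\ge1$. The entries of $Y$ have absolute value at most $10\ell$. By Cramer's rule, those of $Y^{-1}$ have absolute value at most $(d-1)!\,(10\ell)^{d-1}$.

A difference of points of the two hulls has the form $\ell^{-1}\sum_{i=1}^h\alpha_i(y_i-y_0)$. Here $\sum_{i=1}^h|\alpha_i|\ge1$, since one of the two sets omits the index 0. Therefore
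$$1\le d^2(d-1)!\,(10\ell)^{d-1}\|Y\alpha\|.$$
The difference has norm at least $\|Y\alpha\|/\ell$, so we may take $2\gamma=(d\cdot d!\,(10\ell)^d)^{-1}$. ∎

### 6.2 Passing to the next scale

Set
$$\nu=k^3+2,\qquad A=\Delta^2\nu,$$
and take $\gamma$ from Lemma 8. Then $\nu!>n$, and $A$ and $1/\gamma$ are both $2^{O(k)}$.

Next set
$$K=2^{C_0k^2},\qquad T=K^\theta,$$
where $C_0$ is a sufficiently large integer depending only on $m$. We have $T\ge K^\varepsilon=2^{C_0k}$, so we may assume
$$K^\varepsilon\ge48m,\qquad T\ge24/\gamma.\tag{4}$$
One more requirement on $C_0$ appears in (7). None of the factors written $2^{O(k)}$ depends on $C_0$.

Let $s$ be dyadic and $t=s^\theta$. Call $g:X\to\mathbb R^d$ *$s$-admissible* if:

- **(A1)** $\sigma(x,y)\le s/K$ implies $\|g(x)-g(y)\|\le t$;
- **(A2)** each grid cube $t(q+[0,1)^d)$, $q\in\mathbb Z^d$, meets the images of at most $A$ of the $s$-cells.

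**Proposition 9.** If $g$ is $s$-admissible, then there is an $(s/K)$-admissible map $g'$ such that:

**(i)** $\|g'(x)-g(x)\|\le3t$ for all $x$;

**(ii)** $\|x-y\|>3Ds$ implies $\|g'(x)-g'(y)\|\ge\gamma t$.

*Proof.* Let $q(x)=\lfloor g(x)/t\rfloor\in\mathbb Z^d$. In each grid cube of side $t$, number the $s$-cells whose images meet it by distinct elements of $\{1,\dots,A\}$. Let $j(x)$ be the number of the $s$-cell of $x$ in the cube containing $g(x)$, and put $\tau(x)=(q(x),j(x))$. Points with the same value of $\tau$ lie in the same $s$-cell.

Call the $(s/K)$-cells *fine cells*, and let $C(x)$ be the fine cell containing $x$. Give each fine cell $C$ an independent uniform label $\xi_C\in[0,1]^d$.

Take the functions $\psi_v$ of Lemma 6 at scale $s/K$. For each $v$, fix a point $x_v$ with $\psi_v(x_v)>0$. Define
$$\pi_v=tP(\tau(x_v))+\gamma t\,\xi_{C(x_v)},\qquad g'(x)=\sum_v\psi_v(x)\,\pi_v .$$

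If $v\in V(x)$, then $\sigma(x,x_v)\le s/K$, so $\|g(x)-g(x_v)\|\le t$ by (A1). Consequently,
$$\|q(x_v)-q(x)\|\le1,\qquad\|\pi_v-g(x)\|\le3t,\qquad C(x_v)\text{ is adjacent to }C(x).\tag{5}$$
This proves (i). We show that (ii) and (A1) also hold for every choice of labels, and that (A2) holds with positive probability.

**Proof of (ii).** Let $\|x-y\|>3Ds$. If $\|g(x)-g(y)\|>7t$, then (ii) follows from (i).

Otherwise $\|q(x)-q(y)\|\le7$. Put
$$F=\{\tau(x_v):v\in V(x)\},\qquad F'=\{\tau(x_v):v\in V(y)\}.$$
These sets are disjoint. Indeed, a common element would give $v\in V(x)$ and $v'\in V(y)$ with $x_v,x_{v'}$ in one $s$-cell. Three applications of (C1) would then give $\|x-y\|\le3Ds$.

By (5), the vectors $q$ occurring in $F\cup F'$ are pairwise within 9. Lemma 8 shows that the $P$-terms contribute a vector of norm at least $2\gamma t$ to $g'(x)-g'(y)$. The $\xi$-terms contribute a difference of two points of $\gamma t[0,1]^d$, which has norm at most $\gamma t$. This proves (ii).

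**Proof of (A1) for $g'$.** Let $\sigma(x,y)\le s/K^2$. By (5) and (A1) for $g$, we have $\|\pi_v-g(x)\|\le4t$ for all $v\in V(x)\cup V(y)$. Lemma 6 and (4) give
$$\|g'(x)-g'(y)\|=\Big\|\sum_v\big(\psi_v(x)-\psi_v(y)\big)\big(\pi_v-g(x)\big)\Big\|\le\frac{48mt}K\le\frac tT=(s/K)^\theta .$$

**Proof of (A2) for $g'$.** Fix a grid cube $Q$ of side $t/T$. For a fine cell $C$, let $E_{C,Q}$ be the event that $g'(C)$ meets $Q$.

*Few cells can reach $Q$.* By (i), only points of the deterministic set
$$X_Q=\{x:\operatorname{dist}(g(x),Q)\le3t\}$$
can be mapped into $Q$. On $X_Q$, each coordinate of $q(x)$ ranges over at most 8 consecutive integers. Thus $X_Q$ meets at most $8^dA$ of the $s$-cells. By (C3), it meets at most $2^{O(k)}K^{m(1-2\varepsilon)}$ fine cells.

*Each is unlikely to reach $Q$.* Fix a fine cell $C$. For $x\in C\cap X_Q$ and $v\in V(x)$, the pair $(\tau(x_v),C(x_v))$ belongs to a deterministic list of at most $10^dA\Delta$ pairs, by (5) and (C2). A pair $(\tau,C')$ in this list specifies the random point $tP(\tau)+\gamma t\xi_{C'}$. All these points lie in one cube of side $11t$.

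If $E_{C,Q}$ occurs, then some convex combination of $m$ of these points, with repetitions allowed, lies in $Q$. Round its first $m-1$ coefficients down to multiples of $1/T$, and add the remainder to the last coefficient. This moves the combination by at most $11mt/T$. The rounded combination therefore lies in the cube $Q^+$ of side $23mt/T$ concentric with $Q$.

There are at most $(10^dA\Delta)^m$ tuples of pairs and at most $(2T)^{m-1}$ rounded coefficient vectors. Fix one of each. In the resulting combination, some label $\xi_{C'}$ has total coefficient at least $\gamma t/m$. Conditioned on all other labels, the combination is uniform on a cube of side at least $\gamma t/m$. So it lies in $Q^+$ with probability at most $(23m^2/(\gamma T))^d$.

Since $d-(m-1)=m$, a union bound gives
$$\Pr[E_{C,Q}]\le(10^dA\Delta)^m(2T)^{m-1}\Big(\frac{23m^2}{\gamma T}\Big)^d\le2^{O(k)}T^{-m}.\tag{6}$$
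Now $T^{-m}=K^{-m(1-\varepsilon)}$. Summing over the fine cells that meet $X_Q$, we obtain
$$\lambda_Q:=\sum_C\Pr[E_{C,Q}]\le2^{O(k)}K^{-m\varepsilon}\le1,\tag{7}$$
provided $C_0$ is large enough.

*No cube is overloaded.* By (5), the event $E_{C,Q}$ depends only on the labels of the cells adjacent to $C$. Call this set of cells the neighborhood of $C$. By (C2), it intersects the neighborhoods of at most $\Delta^2$ cells, including $C$ itself.

Suppose more than $A=\Delta^2\nu$ of the events $E_{C,Q}$ occur. We can then greedily select $\nu$ of them whose cells have pairwise disjoint neighborhoods. For any fixed $\nu$ cells with pairwise disjoint neighborhoods, the events are independent. A union bound over such sets of cells gives
$$\Pr[Q\text{ meets the images of more than }A\text{ fine cells}]\le\frac{\lambda_Q^\nu}{\nu!}\le\frac{\lambda_Q}{\nu!}.$$

For every choice of labels, at most $n$ pairs $(C,Q)$ satisfy $g'(C)\cap Q\ne\emptyset$, because each point of $X$ gives one pair. Hence $\sum_Q\lambda_Q\le n$. The probability that (A2) fails is therefore at most $n/\nu!<1$, and some choice of labels makes $g'$ admissible. ∎

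## 7. Proof of Theorem 3

Choose a dyadic $s_0\ge K\operatorname{diam}X$, and put $s_i=s_0K^{-i}$ and $t_i=s_i^\theta$.

All $s_0$-cells are mutually adjacent, so there are at most $\Delta\le A$ of them. Hence $g_0\equiv0$ is $s_0$-admissible. Repeated application of Proposition 9 gives $s_i$-admissible maps $g_i$ for all $i\geq 0$. Since $T\ge2$, part (i) of that proposition shows that they converge to a map $f:X\to\mathbb R^d$ with
$$\|f(x)-g_i(x)\|\le6t_i\qquad\text{for all }x\text{ and }i.\tag{8}$$

Fix distinct $x,y\in X$.

*Upper bound.* Since $0<\sigma(x,y)\le s_1$, there is $i\ge0$ with $s_{i+2}<\sigma(x,y)\le s_{i+1}$. By (A1) and (8),
$$\|f(x)-f(y)\|\le13t_i\le13K^2\sigma(x,y)^\theta\le13K^2\|x-y\|^\theta .$$

*Lower bound.* Let $i$ be the least index with $3Ds_i<\|x-y\|$. Then $i\ge1$, so $s_i\ge\|x-y\|/(3DK)$. Proposition 9(ii) gives $\|g_{i+1}(x)-g_{i+1}(y)\|\ge\gamma t_i$. By (8) and (4),
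$$\|f(x)-f(y)\|\ge\gamma t_i-\frac{12t_i}T\ge\frac{\gamma t_i}2\ge\frac{\gamma}{6DK}\,\|x-y\|^\theta .$$

The distortion of $f$ is thus at most $78K^3D/\gamma\le n^{1/m}2^{O(k^2)}$. This proves Theorem 3, and with it Theorem 1 and Corollary 2. ∎
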